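\documentclass[12pt]{article}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\usepackage{times, a4wide, url}

\def \RR {\mathbb R}
\def \EE {\mathbb E}
\def \id {{\rm Id}}
\def \Tr {{\rm Tr}}
\def \var {{\rm Var}\,}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Distances between convex bodies via the nearest-point map}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a short, elementary proof of the theorem of Bizeul and Klartag that the Banach--Mazur distance between two $n$-dimensional convex bodies, not necessarily symmetric, is at most $n$ times a power of $\log n$. The proof yields
$$ d_{BM}(K_1,K_2) \leq C n \log n, $$
the sharper bound recently obtained by Bizeul. It uses no stochastic localization, no estimate of thin-shell, slicing or KLS type, and no $K$-convexity theorem.

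\medskip
We use Brouwer's theorem to position a convex body so that its nearest-point map has Gaussian mean zero and mean Jacobian $\id/2$. A single Gaussian inequality, applied to this map and to its complement, then bounds both $M$ and $M^*$.
\end{abstract}

\section{Introduction}

\subsection{Main results}

Throughout, $n \geq 2$, and a convex body is a compact, convex subset of $\RR^n$ with non-empty interior. The Banach--Mazur distance $d_{BM}(K_1,K_2)$ is the infimum of those $\lambda \geq 1$ for which the convex bodies $K_1, K_2$ have invertible affine images $\tilde K_1, \tilde K_2$ with
$$ \tilde K_1 \subseteq \tilde K_2 \subseteq \lambda \tilde K_1. $$
John's theorem \cite{John} bounds this distance by $n$ for centrally-symmetric bodies, and Gluskin \cite{Glu} showed that the order $n$ is attained. Without symmetry, John's theorem gives only $n^2$. Rudelson \cite{Rud} lowered this to $n^{4/3}$, up to logarithmic factors. The correct power of $n$ was found by Bizeul and Klartag \cite{BK}, whose main theorem is the bound $Cn \log^{\alpha} n$, proved with $\alpha = 4$. Bizeul \cite{Biz} subsequently reached $\alpha = 1$. Our purpose is to give a simple proof of the theorem in this stronger form.

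\begin{theorem} \label{thm_main}
There is a universal constant $C > 0$ such that any two convex bodies $K_1, K_2 \subseteq \RR^n$ satisfy
$$ d_{BM}(K_1,K_2) \leq C n \log n. $$
\end{theorem}

The proofs in \cite{Biz, BK} take place in the isotropic position. We work in a different position, in which the required estimates are much easier. For a convex body $K$, let $P(x) = P_K(x)$ be the point of $K$ nearest to $x \in \RR^n$. Let $G$ be a standard Gaussian vector in $\RR^n$. We call $K$ {\it balanced} if
\begin{equation} \label{eq_bal}
\EE P(G) = 0 \qquad \text{and} \qquad \EE \, P(G) \otimes G = \frac{\id}{2}.
\end{equation}
That is, the best affine approximation to $P(G)$ in mean square is $G/2$. For example, the cube $[-a,a]^n$ is balanced when the interval $[-a,a]$ has Gaussian measure $1/2$. Theorem \ref{thm_main} is a consequence of the next two statements.

\begin{theorem} \label{thm_pos}
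Every convex body has a balanced invertible affine image.
\end{theorem}

\begin{theorem} \label{thm_rot}
If $K_1, K_2 \subseteq \RR^n$ are balanced and $U$ is uniformly distributed in $O(n)$, then the inclusion
$$ U(K_1) \subseteq C \sqrt{n \log n} \cdot K_2 $$
holds with probability at least $9/10$.
\end{theorem}

The paper \cite{BK} also contains results on the isotropic position itself, and on the partial containment distance. We do not reprove those here.

\subsection{Gaussian comparison}

By a {\it gauge} we mean a convex, positively $1$-homogeneous function $\| \cdot \|$ from a finite-dimensional real vector space to $[0,\infty)$. It need not be even. The following inequality says that a Lipschitz perturbation with no affine part cannot shrink a Gaussian vector by much, in any gauge.

\begin{theorem} \label{thm_comp}
Let $F: \RR^n \to \RR^n$ be a $1$-Lipschitz map which is the gradient of a function. Assume that $\EE F(G) = 0$ and $\EE \, F(G) \otimes G = 0$. Then for every gauge on $\RR^n$,
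$$ \EE \| G \| \leq 16 \sqrt{\log (2n)} \cdot \EE \| G + F(G) \|. $$
\end{theorem}

If $K$ is balanced, then the reflection $F(x) = 2P(x) - x$ satisfies these assumptions, and so does $-F$. The first choice controls the Minkowski functional $\| x \|_K = \inf \{ \lambda > 0 \, ; \, x \in \lambda K \}$. The second controls the support function $h_K(x) = \max_{y \in K} \langle x,y \rangle$. Writing $B^n$ for the Euclidean unit ball, we obtain:

\begin{corollary} \label{cor_MM}
A balanced convex body $K \subseteq \RR^n$ satisfies
\begin{equation} \label{eq_radii}
\frac{1}{16} B^n \subseteq K \subseteq 4n B^n,
\end{equation}
as well as
\begin{equation} \label{eq_MM}
\EE \| G \|_K \leq 32 \sqrt{\log (2n)} \qquad \text{and} \qquad \EE h_K(G) \leq 8 n \sqrt{\log (2n)}.
\end{equation}
\end{corollary}

The spherical averages $M(K)$ and $M^*(K)$ of $\| \cdot \|_K$ and $h_K$ are the two expectations in (\ref{eq_MM}) divided by $\EE |G| \geq c \sqrt{n}$. Hence $M(K) M^*(K) \leq C \log n$ in the balanced position. For symmetric bodies, the existence of a position with this property is the classical theorem of Figiel and Tomczak-Jaegermann \cite{FT}, Lewis \cite{Lew} and Pisier \cite{Pis82}. For general bodies it is due to Bizeul \cite{Biz}, and the simplex shows that it is sharp \cite{BLPS}.

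\medskip Let us compare the arguments. In \cite{BK}, the bound on $M$ comes from stochastic localization together with a polylogarithmic bound on the KLS constant, and the bound on $M^*$ is a separate theorem of E.~Milman \cite{EM}. In \cite{Biz}, Milman's theorem is replaced by a heat-flow argument and the comparison theorem of Eldan and Lehec \cite{EL}, which also rests on stochastic localization. The KLS bound is replaced there by the dimension-free bound on third moments of log-concave measures from \cite{CK, Let}. Paouris and Pathak \cite{PP} obtain sharp mean-width bounds in Bobkov's Gaussian position, again by stochastic localization. Brazitikos and Pandis \cite{BP} give deterministic bounds on $M$ and $M^*$ through centroid bodies, in the symmetric case. The proof below involves no log-concave measure other than the Gaussian. Beyond basic analysis and convexity, it quotes only Brouwer's theorem, the Gaussian Poincar\'e inequality and the Sudakov--Fernique inequality.

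\medskip Several ideas are borrowed. The closest precedent we know for the balanced position is in OpenAI's work on the Mahler conjecture \cite{OAI}. There, Gaussian vectors are projected onto a cone and onto its dual, and coordinates are chosen by a fixed-point argument so as to normalize an average of the Jacobians. Our normalization is different, and we use no result of that paper. For other relations between nearest-point maps and Gaussian width, see Pathak and Zhivotovskiy \cite{PZ}. Isolating the linear part of a function by a semigroup is the idea behind Pisier's work on $K$-convexity \cite{Pis82}. Our smoothing step is a static counterpart of the principle, due to Eldan \cite{Eld} and central to \cite{BK}, that the covariance process moves little in operator norm over short times. Finally, the passage from Corollary \ref{cor_MM} to Theorem \ref{thm_main} is the standard random rotation argument, used in the same way in \cite{BK}.

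\medskip Section \ref{sec_proj} recalls the properties of nearest-point maps and proves Theorem \ref{thm_pos}. Section \ref{sec_comp} is devoted to Theorem \ref{thm_comp}, and the remaining statements are deduced in Section \ref{sec_dist}. The Appendix contains the short proof of a classical inequality for Gaussian matrices.

\medskip We write $|x|$ for the Euclidean norm, $x \otimes y$ for the matrix $(x_i y_j)$, and $A^*$ and $\| A \|_{op}$ for the transpose and the operator norm of a matrix $A$. The Jacobian matrix of a map $F$ is $DF$, and $K^\circ = \{ h_K \leq 1 \}$ is the polar of $K$. The vector $G'$ is always an independent copy of $G$. The letters $c, C$ stand for positive universal constants.

\section{Nearest-point maps and the balanced position}
\label{sec_proj}

Given a convex body $K$ with nearest-point map $P$, we set
$$ Q(x) = x - P(x) \qquad \text{and} \qquad F(x) = P(x) - Q(x). $$
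Note that (\ref{eq_bal}) holds for $P$ if and only if it holds for $Q$. The following facts about the decomposition $x = P(x) + Q(x)$ are standard; see Moreau \cite{Mor}.

\begin{lemma} \label{lem_proj}
The maps $P, Q$ and $F$ are $1$-Lipschitz, and each is the gradient of a function. Moreover,
\begin{equation} \label{eq_hQ}
\EE h_K(Q(G)) \leq \frac{n}{4}.
\end{equation}
\end{lemma}

\begin{proof}
The nearest point satisfies $\langle Q(x), y - P(x) \rangle \leq 0$ for all $y \in K$. Therefore
$$ h_K(Q(x)) = \langle Q(x), P(x) \rangle = \frac{|x|^2 - |F(x)|^2}{4} \leq \frac{|x|^2}{4}, $$
which gives (\ref{eq_hQ}). Next, put $p = P(x) - P(x')$ and $q = Q(x) - Q(x')$. Adding the inequalities $\langle Q(x), p \rangle \geq 0$ and $\langle -Q(x'), p \rangle \geq 0$, we get $\langle p,q \rangle \geq 0$. Hence $|p|$, $|q|$ and $|p-q|$ are all at most $|p+q| = |x-x'|$. Finally, $P(x)$ is a subgradient at $x$ of the convex function $x \mapsto \max_{y \in K} [\langle x,y \rangle - |y|^2/2]$. Being continuous, $P$ is the gradient of this function, and so $Q$ and $F$ are gradients too.
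\end{proof}

A Lipschitz map is differentiable almost everywhere, and its Jacobian is its distributional derivative. In particular, the Jacobian of a Lipschitz gradient map is symmetric almost everywhere. By Gaussian integration by parts, $\EE \, P(G) \otimes G = \EE \, DP(G)$ is thus a symmetric matrix.

\begin{lemma} \label{lem_scalar}
Let $f: \RR^n \to \RR$ be $1$-Lipschitz, and suppose that $\EE f(G) \langle G, v \rangle \geq 1/2$ for some unit vector $v$. Then $\EE |f(G)| \geq 1/8$.
\end{lemma}

\begin{proof}
Let $g = \langle G,v \rangle$, and let $\bar g$ be the point of $[-2,2]$ nearest to $g$. Then $g - \bar g$ has mean zero and $|g - \bar g| \leq g^2/8$. The Gaussian Poincar\'e inequality gives $\var f(G) \leq \EE |\nabla f(G)|^2 \leq 1$. By Cauchy--Schwarz,
$$ \frac12 \leq \EE f(G) \bar g + \EE f(G) (g - \bar g) \leq 2 \EE |f(G)| + \frac{\sqrt{\EE g^4}}{8} \leq 2 \EE |f(G)| + \frac14, $$
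and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_pos}]
We may assume that $B^n \subseteq K \subseteq \rho B^n$ for some $\rho \geq 1$. Consider the Euclidean space of pairs $w = (S,z)$, where $S$ is a symmetric $n \times n$ matrix and $z \in \RR^n$. Let $P, Q$ be the maps associated with the body $K_w = e^S K + z$, and define a vector field on this space by
$$ V(w) = \left( \EE \, P(G) \otimes G - \frac{\id}{2}, \ \EE P(G) \right). $$
We need to find a zero of $V$. The field is continuous. Indeed, if $w_j \to w$, then the points $P_{K_{w_j}}(x)$ are bounded uniformly in $j$ and $x$, and for fixed $x$ their only possible limit point is the point of $K_w$ nearest to $x$. So dominated convergence applies.

\medskip Suppose that $V$ has no zero. For each $r > 0$, Brouwer's theorem gives a fixed point of the map $w \mapsto -r V(w)/|V(w)|$ on the ball $\{ |w| \leq r \}$. This point satisfies
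\begin{equation} \label{eq_inward}
V(w) = -\mu w \qquad \text{for some } \mu > 0,
\end{equation}
and $|w| = r$. To reach a contradiction, we show that the solutions of (\ref{eq_inward}) form a bounded set.

\medskip Let $w = (S,z)$ be a solution, let $v$ be a unit eigenvector of $S$ with eigenvalue $\lambda$, and put $g = \langle G,v \rangle$. Since $P(G) + Q(G) = G$, equation (\ref{eq_inward}) gives
$$ \EE \langle P(G), v \rangle g = \frac12 - \mu \lambda, \qquad \EE \langle Q(G), v \rangle g = \frac12 + \mu \lambda, \qquad \EE Q(G) = \mu z. $$
If $\lambda \leq 0$, we use that $P(G) - z \in e^S K$ to get
$$ \frac12 \leq \EE \langle P(G) - z, v \rangle g \leq \rho e^{\lambda} \, \EE |g| \leq \rho e^\lambda. $$
If $\lambda \geq 0$, we use that $z \pm e^\lambda v \in K_w$. By (\ref{eq_hQ}) and Lemma \ref{lem_scalar},
$$ \frac n4 \geq \EE h_{K_w}(Q(G)) \geq \EE \langle Q(G), z \rangle + e^\lambda \, \EE |\langle Q(G), v \rangle| \geq \mu |z|^2 + \frac{e^\lambda}{8} \geq \frac{e^\lambda}{8}. $$
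Thus all eigenvalues of $S$ lie in $[-\log(2\rho), \log(2n)]$. Lastly, $-(1+\mu) z = \EE P(G) - z$ belongs to the convex set $e^S K$, whence $|z| \leq 2n\rho$. The solutions are therefore bounded, as required.
\end{proof}

\section{Comparing a Gaussian vector with its perturbations}
\label{sec_comp}

We begin with two standard Gaussian inequalities. The second is due to Maurey and Pisier \cite{Pis86}. We recall the proofs, which do not require the gauge to be even.

\begin{lemma} \label{lem_MP}
(i) For every gauge on $\RR^n$ and every $n \times n$ matrix $A$,
$$ \EE \| AG \| \leq \| A \|_{op} \, \EE \| G \|. $$
(ii) Let $f$ be a smooth Lipschitz map from $\RR^n$ to a finite-dimensional space equipped with a gauge. If $\EE f(G) = 0$, then
$$ \EE \| f(G) \| \leq \frac{\pi}{2} \, \EE \Big\| \sum_{i=1}^n G_i' \, \partial_i f(G) \Big\|. $$
\end{lemma}

\begin{proof}
For (i), we may assume that $\| A \|_{op} = 1$. Then $AG + (\id - AA^*)^{1/2} G'$ is a standard Gaussian vector whose conditional expectation given $G$ is $AG$, and Jensen's inequality applies.

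For (ii), let $X_\theta = G \sin \theta + G' \cos \theta$, with derivative $\dot X_\theta$ in $\theta$. By Jensen's inequality,
$$ \EE \| f(G) \| \leq \EE \| f(G) - f(G') \| \leq \int_0^{\pi/2} \EE \| Df(X_\theta) \dot X_\theta \| \, d\theta. $$
For each $\theta$, the pair $(X_\theta, \dot X_\theta)$ has the law of $(G,G')$.
\end{proof}

We also need the non-commutative Khintchine inequality of Lust-Piquard \cite{LP}, in the following well-known form. It is proved in the Appendix.

\begin{proposition} \label{prop_nck}
If $H_1,\ldots,H_n$ are symmetric $n \times n$ matrices with $\sum_i |H_i v|^2 \leq \sigma^2$ for all unit vectors $v$, where $\sigma > 0$, then
$$ \EE \Big\| \sum_{i=1}^n G_i H_i \Big\|_{op} \leq \sigma \sqrt{2 \log (2n)}. $$
\end{proposition}

To prove Theorem \ref{thm_comp}, we smooth $x + F(x)$ by the Ornstein--Uhlenbeck operator with correlation $t$. This multiplies the linear term by $t$. Since $F$ has no affine part, Lemma \ref{lem_MP}(ii) can be applied to its smoothed version twice, and each application gains a factor of $t$.

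\begin{proof}[Proof of Theorem \ref{thm_comp}]
Let $0 < t < 1$, put $s = \sqrt{1-t^2}$, and define the smooth map
$$ F_t(x) = \EE F(tx + sG'). $$
The vector $Z = tG + sG'$ is standard Gaussian, and $tG + F_t(G)$ is the conditional expectation of $Z + F(Z)$ given $G$. By the triangle inequality and Jensen's inequality,
\begin{equation} \label{eq_split}
t \, \EE \| G \| \leq \EE \| G + F(G) \| + \EE \| -F_t(G) \|.
\end{equation}
We show that the last term can be absorbed in the left-hand side. Almost everywhere, the matrix $J = DF$ is symmetric with $\| J \|_{op} \leq 1$. Also, $\EE J(G) = \EE \, F(G) \otimes G = 0$. We have
$$ DF_t(x) = t \, \EE J(tx + sG'), \qquad H_i(x) := \partial_i DF_t(x) = \frac{t^2}{s} \, \EE \left[ G_i' \, J(tx + sG') \right], $$
where the second formula is obtained by differentiating the Gaussian density. In particular, $F_t$ and $DF_t$ are Lipschitz, and both have Gaussian mean zero. The variables $G_1',\ldots,G_n'$ are orthonormal in $L^2$. Hence Bessel's inequality, applied in each coordinate, shows that for all $x$ and all unit vectors $v$,
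\begin{equation} \label{eq_bessel}
\sum_{i=1}^n |H_i(x) v|^2 \leq \frac{t^4}{s^2} \, \EE |J(tx + sG') v|^2 \leq \frac{t^4}{s^2}.
\end{equation}
Apply Lemma \ref{lem_MP}(ii) to $-F_t$, and then Lemma \ref{lem_MP}(i) conditionally on $G$:
\begin{equation} \label{eq_first}
\EE \| -F_t(G) \| \leq \frac{\pi}{2} \, \EE \| -DF_t(G) G' \| \leq \frac{\pi}{2} \, \EE \| DF_t(G) \|_{op} \cdot \EE \| G \|.
\end{equation}
Now apply Lemma \ref{lem_MP}(ii) to the matrix-valued map $DF_t$ with the operator norm. By (\ref{eq_bessel}) and Proposition \ref{prop_nck}, used conditionally on $G$,
\begin{equation} \label{eq_second}
\EE \| DF_t(G) \|_{op} \leq \frac{\pi}{2} \, \EE \Big\| \sum_{i=1}^n G_i' H_i(G) \Big\|_{op} \leq \frac{\pi}{2} \cdot \frac{t^2}{s} \sqrt{2 \log (2n)}.
\end{equation}
Choose $t = 1/(8 \sqrt{\log (2n)})$, so that $s \geq 0.99$. Then (\ref{eq_first}) and (\ref{eq_second}) give
$$ \EE \| -F_t(G) \| \leq \frac{\pi^2 \sqrt{2}}{32 s} \, t \, \EE \| G \| \leq \frac t2 \, \EE \| G \|. $$
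Substituting in (\ref{eq_split}), we obtain $\EE \| G \| \leq (2/t) \, \EE \| G + F(G) \|$, which is the assertion.
\end{proof}

\begin{remark}
The order $\sqrt{\log n}$ in Theorem \ref{thm_comp} cannot be improved. For the reflection $F$ of the balanced cube $[-a,a]^n$ we have $\| G + F(G) \|_\infty \leq 2a < 2$, while $\EE \| G \|_\infty \geq c \sqrt{\log n}$.
\end{remark}

\section{The $MM^*$ estimate and the distance bound}
\label{sec_dist}

\begin{proof}[Proof of Corollary \ref{cor_MM}]
Let $v$ be a unit vector. By (\ref{eq_bal}), the functions $\langle P, v \rangle$ and $\langle Q, v \rangle$ have Gaussian mean zero and satisfy the assumptions of Lemma \ref{lem_scalar}. Their positive parts therefore satisfy
$$ \EE \langle P(G), v \rangle_+ \geq \frac{1}{16} \qquad \text{and} \qquad \EE \langle Q(G), v \rangle_+ \geq \frac{1}{16}. $$
Since $P(G) \in K$, the first inequality shows that $h_K(v) \geq 1/16$. This gives the left inclusion in (\ref{eq_radii}). If $rv \in K$ with $r > 0$, then $K$ contains both $0$ and $rv$, and by (\ref{eq_hQ}),
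$$ \frac n4 \geq \EE h_K(Q(G)) \geq r \, \EE \langle Q(G), v \rangle_+ \geq \frac{r}{16}. $$
This gives the right inclusion. In particular, $\| \cdot \|_K$ and $h_K$ are gauges.

\medskip By Lemma \ref{lem_proj} and (\ref{eq_bal}), Theorem \ref{thm_comp} applies to $F = P - Q$ and to $-F$. Since $G + F(G) = 2P(G)$ and $G - F(G) = 2Q(G)$, it yields
\begin{align*}
\EE \| G \|_K & \leq 32 \sqrt{\log (2n)} \cdot \EE \| P(G) \|_K \leq 32 \sqrt{\log (2n)}, \\
\EE h_K(G) & \leq 32 \sqrt{\log (2n)} \cdot \EE h_K(Q(G)) \leq 8 n \sqrt{\log (2n)}. \qedhere
\end{align*}
\end{proof}

For convex bodies $K,T$ with the origin in their interiors and a matrix $A$, set
$$ \| A: K \to T \| = \max_{x \in K, \, y \in T^\circ} \langle Ax, y \rangle. $$
This is the least $\lambda \geq 0$ with $A(K) \subseteq \lambda T$, and it is convex in $A$. The last ingredient is Chevet's inequality \cite{Che} for orthogonal matrices, as in \cite{BG, DMT} and \cite[Section 4]{BK}. We include the usual proof.

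\begin{lemma} \label{lem_chevet}
Suppose that $K \subseteq a B^n$ and $T^\circ \subseteq b B^n$. If $U$ is uniformly distributed in $O(n)$, then
$$ \EE \| U: K \to T \| \leq \sqrt{6/n} \, \big( a \, \EE \| G \|_T + b \, \EE h_K(G) \big). $$
\end{lemma}

\begin{proof}
Let $\Gamma$ be an $n \times n$ matrix of independent standard Gaussians, independent of $U$. Consider the centered Gaussian processes
$$ X_{x,y} = \langle \Gamma x, y \rangle, \qquad Y_{x,y} = \sqrt{2} \left( a \langle G, y \rangle + b \langle G', x \rangle \right) \qquad (x \in K, \ y \in T^\circ). $$
Writing $x \otimes y - x' \otimes y' = x \otimes (y-y') + (x-x') \otimes y'$, we see that
$$ \EE |X_{x,y} - X_{x',y'}|^2 \leq 2a^2 |y-y'|^2 + 2b^2 |x-x'|^2 = \EE |Y_{x,y} - Y_{x',y'}|^2. $$
The Sudakov--Fernique inequality \cite[Section 7.2]{Ver} states that such a comparison of increments implies $\EE \sup X \leq \EE \sup Y$. That is,
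\begin{equation} \label{eq_chevet}
\EE \| \Gamma: K \to T \| \leq \sqrt{2} \, \big( a \, \EE \| G \|_T + b \, \EE h_K(G) \big).
\end{equation}
Let $W = (\Gamma^* \Gamma)^{1/2}$. By rotation invariance, $UW$ has the law of $\Gamma$, and $\EE W = \delta \cdot \id$ for some $\delta > 0$. Jensen's inequality thus gives $\delta \, \EE \| U: K \to T \| \leq \EE \| \Gamma: K \to T \|$. Finally, by H\"older's inequality,
$$ n \delta = \EE \Tr [W] \geq \frac{(\EE \Tr [W^2])^{3/2}}{(\EE \Tr [W^4])^{1/2}} = \frac{n^3}{\sqrt{n^2(2n+1)}} \geq n \sqrt{n/3}. $$
Together with (\ref{eq_chevet}), this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_rot}]
By (\ref{eq_radii}), we may take $a = 4n$ and $b = 16$ in Lemma \ref{lem_chevet}. Then (\ref{eq_MM}) gives
$$ \EE \| U: K_1 \to K_2 \| \leq 256 \sqrt{6 n \log (2n)}, $$
and the theorem follows by Markov's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
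By Theorem \ref{thm_pos}, we may suppose that both bodies are balanced. Put $\lambda = C \sqrt{n \log n}$, with $C$ as in Theorem \ref{thm_rot}. Each of the inclusions $U(K_1) \subseteq \lambda K_2$ and $U^{-1}(K_2) \subseteq \lambda K_1$ fails with probability at most $1/10$, so some $U \in O(n)$ satisfies both. For this $U$,
$$ K_2 \subseteq \lambda U(K_1) \subseteq \lambda^2 K_2. $$
Hence $d_{BM}(K_1,K_2) \leq \lambda^2 = C^2 n \log n$.
\end{proof}

\appendix
\section{Appendix: Proof of Proposition \ref{prop_nck}}

We follow the standard moment argument; see, e.g., van Handel \cite{vH}. Let $X = \sum_i G_i H_i$ and let $p \geq 1$ be an integer. Gaussian integration by parts gives
\begin{equation} \label{eq_ibp}
\EE \Tr [X^{2p}] = \sum_{i=1}^n \EE \, G_i \Tr [H_i X^{2p-1}] = \sum_{i=1}^n \sum_{k + l = 2p-2} \EE \Tr [H_i X^k H_i X^l],
\end{equation}
where $k,l \geq 0$. Let $H = (h_{ab})$ be a symmetric matrix, written in an orthonormal eigenbasis of $X$ with eigenvalues $\lambda_a$. Since $k+l$ is even and $(|\lambda_a|^k - |\lambda_b|^k)(|\lambda_a|^l - |\lambda_b|^l) \geq 0$,
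$$ \Tr [H X^k H X^l] = \sum_{a,b} h_{ab}^2 \, \frac{\lambda_a^k \lambda_b^l + \lambda_a^l \lambda_b^k}{2} \leq \sum_{a,b} h_{ab}^2 \, \frac{\lambda_a^{k+l} + \lambda_b^{k+l}}{2} = \Tr [H^2 X^{2p-2}]. $$
By assumption $\sum_i H_i^2 \leq \sigma^2 \id$, and $X^{2p-2}$ is positive semi-definite. Hence (\ref{eq_ibp}) yields
$$ \EE \Tr [X^{2p}] \leq (2p-1) \sigma^2 \, \EE \Tr [X^{2p-2}], $$
and by induction $\EE \Tr [X^{2p}] \leq n \sigma^{2p} (2p)! / (2^p p!)$. By Jensen's inequality and the Taylor series of $\cosh$, for every $u > 0$,
$$ e^{u \EE \| X \|_{op}} \leq \EE e^{u \| X \|_{op}} \leq 2 \, \EE \Tr [\cosh (uX)] \leq 2n \, e^{u^2 \sigma^2/2}. $$
Taking logarithms and choosing $u = \sqrt{2 \log (2n)} / \sigma$ completes the proof. \qed

\end{document}
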